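\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hh}{\mathfrak h}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title{The projective formal principle for arbitrary curves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the projective formal principle for every connected curve on a smooth complex projective surface, except for genus one curves of fiber type with non-torsion normal bundle, among which there are counterexamples. In higher dimension the principle fails already for smooth hypersurfaces with trivial normal bundle.
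\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth complex projective surface and let $C\subset S$ be a curve, always assumed reduced and connected. We ask how much of $(S,C)$ is determined by the formal completion $\mathscr C$ of $S$ along $C$. The following notions are due to Pereira and Thom \cite{PT} and make sense in any dimension.

\begin{dfn}
The pair $(S,C)$ satisfies the {\bf projective formal principle} if every projective pair $(S',C')$ with $\mathscr C'\simeq\mathscr C$ has a germ along $C'$ biholomorphic to the germ of $S$ along $C$. It satisfies the {\bf birational formal principle} if the biholomorphism can be chosen to be the restriction of a birational map.
\end{dfn}

Without projectivity there are counterexamples, the first of which is Arnold's \cite{Arnold}. Pereira and Thom proved the projective formal principle for smooth curves with trivial normal bundle, and the birational one when such a curve is not a fiber \cite[Theorem A]{PT}. Their argument also covers smooth curves whose normal bundle has finite order not exceeding the Ueda type. For reduced divisors with trivial normal bundle it gives the projective principle only \cite[Remark 4.2, Theorem 4.3]{PT}. On the other hand, Filip and Tosatti \cite{FT} showed that the projective formal principle fails for some elliptic curves with non-torsion normal bundle on rational surfaces.

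\subsection{Arbitrary curves on projective surfaces}
We say that $C=\bigcup C_v$ is of {\bf fiber type} if its intersection matrix is negative semi-definite and degenerate. There is then a unique primitive effective divisor $D$ with support $C$ such that $D\cdot C_v=0$ for all $v$. We say that $C$ is a {\bf fiber} if it supports a fiber of a fibration of $S$. We say that $C$ is of {\bf Halphen type} if it is of fiber type, $K_S\cdot D=0$, and $\OO_D(D)$ is not torsion. Our first main result confines all counterexamples to this last class.

\begin{THM}\label{A}
Let $C$ be a curve, with arbitrary singularities, on a smooth projective surface $S$. If $C$ is not of Halphen type, then $(S,C)$ satisfies the projective formal principle. If $C$ is of fiber type, $\OO_D(D)$ is torsion, and $C$ is not a fiber, then $(S,C)$ satisfies the birational formal principle.
\end{THM}

In particular, the projective formal principle holds for \emph{every} smooth curve of genus different from one, whatever its normal bundle and Ueda type.

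\subsection{Convergence of formal isomorphisms}
A curve of fiber type is {\bf flat} if $\OO_S(D)$ is unitary flat on a neighborhood of $C$. The main case of Theorem \ref{A} is the following stronger statement.

\begin{THM}\label{B}
Let $C\subset S$ be of fiber type, not a fiber, with $K_S\cdot D>0$, and let $(S',C')$ be a projective pair. Then every formal isomorphism $\mathscr C\to\mathscr C'$ converges. If $C$ is not flat, it is the restriction of a birational map.
\end{THM}

Together, the two theorems give the birational formal principle for all smooth curves of finite Ueda type.

The proof in \cite{PT} uses closed rational $1$-forms attached to $C$, which are not available in this generality. We solve instead a nonlinear $\db$-equation with a sequence of weights that tends to infinity on a fixed neighborhood of $C$. The weights come from a quantitative version of Ueda's theory \cite{Ueda} for semistable curves.

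\subsection{Higher dimension}
Even \cite[Theorem A]{PT} is special to surfaces.

\begin{THM}\label{Cthm}
For every $n\ge3$ there is a smooth hypersurface with trivial normal bundle in a projective $n$-fold which does not satisfy the projective formal principle.
\end{THM}

\section{Curves of fiber type}

In this section $C$ is of fiber type. The divisor of a non-zero formal section of a line bundle $L$ meets $D$ non-negatively, so $L\cdot D\ge0$. If $L$ has degree zero on every $C_v$, this divisor is a multiple of $D$.

\subsection{Curves which are not fibers}
The first lemma is a form of Ramanujam's vanishing theorem.

\begin{lemma}\label{L:basic}
If $C$ is not a fiber, then $H^1(S,\OO_S)$ injects into $H^1(\widetilde C,\OO)$, where $\widetilde C$ is the normalization. Moreover $H^1(S,\OO_S(-C))=0$ and $H^0(\mathscr C,\OO)=\C$.
\end{lemma}

\begin{proof}
If a non-zero holomorphic $1$-form on $S$ pulls back to zero on $\widetilde C$, its local primitives vanishing on $C$ glue to a function with divisor $mD$. The nearby level sets are disjoint compact curves, so $C$ is a fiber \cite[Theorem 2.1]{Totaro}. Hodge symmetry gives the first claim, and the second follows. If $g\ne0$ is a formal function vanishing on $C$, its divisor is $mD$, and $1/g$ defines a section of $\OO_S(mD)/\OO_S(-C)$. This section lifts to a rational function with polar divisor $mD$ and no zero on $C$. Hence $C$ would be a fiber.
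\end{proof}

\begin{lemma}\label{L:section}
If $C$ is a section of a fibration $r:S\to B$ and is not a fiber, then $S$ maps onto a $\PP^1$-bundle over $B$ by a birational morphism which is an isomorphism near $C$.
\end{lemma}

\begin{proof}
If the fibers are rational, contract their components disjoint from $C$. Otherwise let $\bar r:\bar S\to B$ be the relatively minimal model. The image $\bar C$ of $C$ satisfies $\bar C^2\ge0$. Filter $\bar r_*K_{\bar S/B}$ by the order of vanishing along $\bar C$. The graded pieces inject into negative powers of $N_{\bar C}$, so $\deg \bar r_*K_{\bar S/B}\le-\bar C^2$. In the absence of multiple fibers this degree is non-negative, and vanishes only if $\bar r$ is locally trivial \cite[Theorem III.18.2]{BHPV}. Thus $\bar C^2=0$, and after a finite \'etale base change $\bar S$ is a product and $\bar C$ is a constant section. Taking a norm, we get a non-constant function near $C$, against Lemma \ref{L:basic}.
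\end{proof}

\subsection{Semistable reduction}\label{SS:reduction}
We call $C$ {\bf semistable} if it has simple normal crossings and $D=C$. Blowing up points of $C$ is compatible with formal isomorphisms and does not affect their convergence, so suppose that $C$ has simple normal crossings. Let $m$ be a common multiple of the multiplicities of $D$. An $m$-th root of $\OO(D)$ defines a cyclic cover. On the minimal resolution of its normalization, $D$ pulls back to $m$ times a reduced simple normal crossing divisor \cite[Section III.10]{BHPV}.

Such a root exists near $C$, where $\OO(D)$ is topologically trivial. It also exists globally on a finite cover of $S$ on which $C$ pulls back to a reduced simple normal crossing divisor \cite[Theorem 4.1.10]{Laz}. Hence there is a generically finite morphism $\pi:\widetilde S\to S$, with $\widetilde S$ smooth and projective, such that all connected components of $\pi^{-1}(C)$ are semistable.

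\section{Ueda theory for semistable curves}\label{S:Ueda}

Here we construct the weights used in Section \ref{S:maps}. Until \S\ref{SS:conseq}, $C$ is semistable and $N=\OO_C(C)$. If $N$ is unitary flat, we extend it as a flat bundle to a neighborhood of $C$. The {\bf type} of $C$ is then the supremum of the integers $k$ for which there are local equations of $C$ with $f_i=\lambda_{ij}f_j(1+O(f_j^k))$, where the $\lambda_{ij}$ are constants of modulus one.

\subsection{Notation and statement}
We write $dd^c=i\partial\db$. We regard $(1,1)$-forms, and expressions such as $|\partial u|$, as functions of a tangent vector. Estimates are meant on a small punctured neighborhood of $C$, and $c,K$ denote positive constants. Let $\omega$ be a K\"ahler form on $S$, and let $\ell$ be a Hermitian metric on $T_S(-\log C)$.

At each node we use coordinates $|x|,|y|<4$ with $C=\{xy=0\}$, and we put $X=-\log|x|$, $Y=-\log|y|$. Statements about the $x$-branch apply to both branches. Let $t=-\log|s_C|$, for a smooth metric on $\OO(C)$ such that $t=X+Y$ on these bidiscs. A {\bf neck} is a region $|x|,|y|\le1$, and its {\bf middle} is defined by $t/3\le X\le2t/3$. The {\bf thick part} is the complement of the necks, and $C^\circ$ is its trace on $C$. We fix a cut-off function $\chi(x)$, equal to $1$ for $|x|\le2$ and supported in $|x|<3$. We also fix a smooth non-decreasing function $\chi_0$ on $\R$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

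Put $X_v=-\log|s_{C_v}|\ge1$. For small $\varepsilon_0>0$, the form $\omega'=\omega-\varepsilon_0\sum dd^c\sqrt{X_v}$ is a complete K\"ahler metric on $S-C$, and
\[
c\,(\omega+t^{-3/2}\ell)\le\omega'\le K\ell .
\]

\begin{prop}\label{P:Ueda}
If $N$ is unitary flat and $C$ has infinite type, then $C$ is flat. In all other cases there is a smooth function $\rho=t+O(1)$, with $|\partial\rho|^2=O(\ell)$, such that $g(\rho)$ is strictly plurisubharmonic and
\begin{equation}\label{E:rho}
dd^c\rho+\rho^{-9/8}|\partial\rho|^2\ \ge\ -o\bigl(1/g'(\rho)\bigr)\,\omega' .
\end{equation}
Here $g(\rho)=\rho^{9/4}$ if $N$ is not unitary flat, and $g(\rho)=e^{3k\rho/2}$ if $C$ has type $k$.
\end{prop}

Strictly plurisubharmonic functions of this kind were constructed by Ueda for smooth curves \cite{Ueda} and nodal rational curves \cite{UedaSing}, and by Koike for certain other nodal curves \cite{Koike}. We follow Ueda's constructions, but we need all dual graphs and the extra inequality \eqref{E:rho}. The first assertion is due to Chen, Filip, Sun, Tosatti and Zhang for elliptic curves \cite{CFSTZ}, and to Koike and Takakura for all smooth curves \cite{KT}. For singular curves under torsion or Diophantine hypotheses, see \cite{Koike,Koike26}.

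\subsection{Interpolation along the dual graph}
Let $\Gamma$ be the dual graph of $C$, with edges of length one, parametrized by $X/t$. Put
\[
\hh=t^{-2}\ell+t^{-1}\bigl(\omega+|\partial t|^2\bigr).
\]
Note that $t^{-2}(|\partial t|+\sqrt\omega)\sqrt\ell=o(\hh)$. Note also that a smooth $(1,1)$-form which pulls back to zero on every $C_v$ is $O(e^{-t}\ell)$.

\begin{lemma}\label{L:graph}
Let $\alpha$ be a smooth real $(1,1)$-form near $C$.
\begin{enumerate}
\item If $\int_{C_v}\alpha=0$ for all $v$, there is a bounded function $p$ with $|\partial p|^2=O(\ell)$ and $dd^cp=\alpha+O(t^{-2}\ell)$.
\item Let $F$ be continuous on $\Gamma$ and smooth on closed edges. Suppose that its outgoing slopes at each vertex $v$ add up to $\frac1\pi\int_{C_v}\alpha$. Then there is a bounded function $q_F$ with $|\partial q_F|^2=O(t^{-2}\ell)$ and
\[
dd^cq_F=t^{-2}F''(X/t)|\partial X|^2+t^{-1}\alpha+o(\hh),
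\]
where the first term occurs only on the necks. If $F$ is multivalued with constant periods, then so is $q_F$, with the same periods.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Solve $dd^cp_v=\alpha$ on $C_v$. Extend $p_v$ smoothly near $C_v$, using $p_v(x)+p_{v'}(y)-p_{v'}(0)$ on a neck joining $C_v$ to $C_{v'}$. The two extensions differ by a constant on that neck. Interpolate between them with a cut-off function of $X/t$.

(2) Take $F_e(X/t)$ on the neck $e$, and $F(v)+\sum_e\chi(x)\bigl(F_e(X/t)-F(v)\bigr)$ on the thick part near $C_v$, with $F_e$ smoothly extended beyond $[0,1]$. Differentiation gives the formula with $\alpha_F=\sum F_e'(0)\,dd^c(\chi X)$ in place of $\alpha$. Apply (1) to $\alpha-\alpha_F$ and add $p/t$.
\end{proof}

\begin{lemma}\label{L:spread}
Let $A\ge0$ be a Hermitian form with $|\partial t|^2=O(A+\omega+t^{-1}\ell)$. Suppose that $\hh=O(A)$ on a region $R$ which is either a neighborhood of a smooth point of $C$ or the middle of a neck. Then there is a bounded function $q$ with
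\[
|\partial q|^2=O(t^{-2}\ell),\qquad dd^cq=O(\hh),\qquad A+dd^cq\ge c\,(A+\hh).
\]
\end{lemma}

\begin{proof}
Every measure of total mass zero on $\Gamma$ is a Laplacian. So we can choose $F$ with $F''\ge1$ on the edges and with positive sums of slopes at the vertices, except at the vertex, or the middle of the edge, corresponding to $R$. We can then choose $\alpha$ positive definite outside $R$. There $dd^cq_F\ge c(t^{-2}\ell+t^{-1}\omega)-o(\hh)$, while $dd^cq_F=O(A)$ on $R$. Take $q=\varepsilon q_F$ with $\varepsilon$ small.
\end{proof}

\subsection{Non-unitary normal bundles}
Each $N|_{C_v}$ has a flat metric. Choose the coordinates at the nodes so that $s_C/xy$ is flat along both branches. Extending the flat metrics, we get functions $t_v=-\log|s_C|_v$ near $C_v$, equal to $X+Y+\mathrm{const}$ on the necks. The constants $c_e=t_{v'}-t_v$ form a cocycle on $\Gamma$. It is not a coboundary, since $N$ is not unitary flat. After adding constants to the $t_v$, we may assume that $\sum c_e=0$ over the edges leaving each vertex.

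There is then a harmonic function $G_v$ on $C_v$ minus the nodes, with singularities $c_eX$. Extend it as in Lemma \ref{L:graph}(1), adding on each neck the regular part of $G_{v'}(y)$ minus its value at $0$. Since $t_{v'}^2-2c_eY-(t_v^2+2c_eX)$ is constant, the functions $t_v^2+2G_v$ differ by constants on the necks. Cancel these constants by adding $q_F$, where $F$ is multivalued and affine on the edges, with zero sums of slopes, and $\alpha=0$. We obtain a single-valued function $\Psi_0=t^2+O(t)$ with
\[
dd^c\Psi_0=2|\partial t_v|^2+o(\hh),\qquad \partial\Psi_0=2t_v\partial t_v+2\partial G_v+O(t^{-1}\sqrt\ell).
\]
The form $A=2|\partial t_v|^2+|\partial\Psi_0|^2/(16\Psi_0)$ is at least $c\hh$ on the middle of a neck with $c_e\neq0$. Let $q$ be given by Lemma \ref{L:spread}, and put $\Psi=\Psi_0+q$. Then $dd^c\Psi+|\partial\Psi|^2/(8\Psi)\ge A+dd^cq-o(\hh)>0$, so $\Psi^{9/8}$ is strictly plurisubharmonic.

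Put $\rho=\sqrt\Psi$. We have $\partial\rho=\partial t_v+O(t^{-1}\sqrt\ell)$ and $\rho\,dd^c\rho=|\partial t_v|^2-|\partial\rho|^2+O(\hh)$. Therefore
\[
dd^c\rho=O\bigl(t^{-2}|\partial\rho|\sqrt\ell+t^{-3}\ell+t^{-2}\omega\bigr).
\]
The left-hand side of \eqref{E:rho} is thus at least $-K(t^{-23/8}\ell+t^{-2}\omega)\ge-K't^{-11/8}\omega'$. As $11/8>5/4$, this case is proved.

\subsection{Finite type}
Suppose that $C$ has type $k<\infty$. Patch the equations $f_i$ by a partition of unity into a smooth section $f$ of $N$. We may assume that $f=xy$ on the bidiscs and that $t=-\log|f|$. Then $f^{-k}-f_i^{-k}$ is smooth, so $\kappa=\db f^{-k}$ is a smooth form vanishing on the bidiscs. Moreover,
\begin{equation}\label{E:class}
\kappa|_C+\db u\neq0\quad\text{for every continuous, piecewise smooth section $u$ of $N^{-k}$ on $C$.}
\end{equation}
Otherwise the $f_i^{-k}$ could be corrected by holomorphic functions so as to agree modulo the ideal of $C$, and the type would exceed $k$.

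As in \cite{Ueda}, we correct $f^{-k}$ to make it nearly pluriharmonic. For this we solve the Poisson equation on $C$ with cylinders of length $\tau$ inserted at the nodes; compare the hybrid Laplacians of \cite{AN}. A family $u_\tau$ is called \emph{rational} if it is a finite combination of fixed objects with coefficients in $\C(\tau)$.

\begin{lemma}\label{L:Poisson}
Let $P$ be a unitary flat line bundle on $C$. Let $\alpha$ be a smooth $P$-valued $2$-form vanishing on the discs $|x|<1$, with $\int_C\alpha=0$ if $P$ is trivial. There is a rational family $u_\tau$ of solutions of $dd^cu=\alpha$ away from the nodes which, on the two branches at a node, has the form
\[
b+\lambda X+u^+(x),\qquad b+\lambda(\tau-Y)+u^-(y).
\]
Here $u^\pm$ are harmonic on the unit disc and vanish at $0$. If $\alpha$ has a primitive vanishing on these discs, we can take $u_\tau=u_\infty+O(1/\tau)$ and $\lambda=O(1/\tau)$.
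\end{lemma}

\begin{proof}
For a section $\hat u$ on $\widetilde C$, let $b,b'$ be its means on the two unit circles around a node. The quadratic form
\[
\int_{\widetilde C}|\nabla\hat u|^2+\frac{2\pi}\tau\sum|b'-b|^2
\]
is coercive modulo the flat sections of $P$ on $C$. So the associated variational problem with source $\alpha$ has a solution $\hat u$. Put $\lambda=(b'-b)/\tau$. The Euler--Lagrange equation says that adding $\lambda X$ and $-\lambda Y$ on the two unit discs yields a solution of the required form.

The solutions of $dd^cu=\alpha$ with logarithmic poles at the nodes form a finite-dimensional affine space. On it, our conditions are linear equations with coefficients affine in $\tau$. They are solvable for all $\tau>0$, hence over $\C(\tau)$.

In the last case the source is bounded by $K\|\nabla\hat u\|$, so $\|\nabla\hat u\|^2+\tau\sum|\lambda|^2$ is bounded. By rationality $\lambda=O(1/\tau)$. The differences $b'-b$ are therefore bounded, and so is $u_\tau$ modulo flat sections.
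\end{proof}

Fix a smooth retraction of the thick part onto $C^\circ$, equal to $x$ on the bidiscs. Substituting $t$ for $\tau$, extend $u_\tau$ to the punctured neighborhood by
\[
\tilde u=b+\lambda X+u^+(x)+u^-(y)\ \text{ on necks},\qquad \tilde u=u+\textstyle\sum\chi(x)u^-(y)\ \text{ elsewhere}.
\]
We claim that there is a section
\[
z=f^{-k}+\sum_{i+j\le k}f^i\bar f^j\,\tilde u_{ij}
\]
of $N^{-k}$ such that the restriction of $dd^cz$ to the level sets of $f$ vanishes on the necks and is $O(|f|^{k+1/2})$ on the thick part.

The vanishing on the necks holds for any such sum. On the thick part, the restriction $\beta$ of $\sqrt{-1}\,\db z$ to the level sets has an asymptotic expansion $\sum f^i\bar f^j\beta_{ij}(t)$, where the $\beta_{ij}$ are rational families of $1$-forms. Adding $f^i\bar f^j\tilde u$ to $z$ adds $dd^cu$ to $d\beta_{ij}$, and otherwise affects only terms of higher total degree. Since $\beta$ is closed on the annuli $xy=\mathrm{const}$, its periods at the two ends of a neck cancel. Hence $\int d\beta_{ij}=0$ whenever the coefficient bundle is trivial. Lemma \ref{L:Poisson} now proves the claim by induction on $i+j$. Its last assertion applies to $u=u_{00}$, because $\beta_{00}=\sqrt{-1}\,\kappa|_C$ at the start.

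Expand $dd^cz$ in the logarithmic frame $(\partial t,\partial X)$ on the necks and $(\partial t,dx)$ on the thick part. A bounded rational function of $t$ has derivative $O(t^{-2})$, and $\lambda''X=O(t^{-2})$. So all coefficients involving $\partial t$ or $\db t$ are $O(t^{-2})$. The form $\partial t$ restricts to zero on the level sets in the necks, and to $O(|f|^k)$ in the thick part. By the claim, the remaining coefficient is zero on the necks and $O(t^{-2}|f|^k)$ elsewhere. We also have
\[
\partial z=2kf^{-k}\partial t+O(\sqrt\omega+t^{-1}\sqrt\ell),\qquad \db z=\kappa+\db\tilde u+O(e^{-t/2}\sqrt\ell).
\]
Consequently, with $A_0=|\partial z|^2+|\partial\bar z|^2$,
\begin{equation}\label{E:z}
|z|\,|dd^cz|\le Kt^{-2}\bigl(|\partial z|+\sqrt\omega+t^{-1}\sqrt\ell\bigr)\sqrt\ell=o(A_0+\hh).
\end{equation}

If $\lim\tau\lambda\neq0$ at some node, then $A_0\ge c\hh$ on the middle of that neck. Otherwise $u_\infty$ is continuous on $C$, and \eqref{E:class} gives $A_0\ge c\ell$ near some smooth point. Apply Lemma \ref{L:spread} to $A_0/2$, and put $\Psi=|z|^2+q$. Since $|\partial\Psi|^2/\Psi\le2A_0+o(A_0+\hh)$, we get
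\[
dd^c\Psi-\frac{|\partial\Psi|^2}{4\Psi}\ \ge\ \frac{A_0}2+dd^cq-o(A_0+\hh)>0 .
\]
Thus $\Psi^{3/4}$ is strictly plurisubharmonic.

Put $\rho=\frac1{2k}\log\Psi$. By \eqref{E:z}, both $dd^c\Psi$ and $|\partial\Psi|^2/\Psi$ equal $|\partial z|^2+O(|\partial z|\sqrt\ell+\ell)$. Hence
\[
dd^c\rho=O\bigl(e^{-kt}|\partial\rho|\sqrt\ell+e^{-2kt}\ell\bigr).
\]
The left-hand side of \eqref{E:rho} is at least $-Kt^{9/8}e^{-2kt}\ell$, which proves this case.

\subsection{Infinite type}
As in \cite{KT}, we run Ueda's majorant argument and use the compactness of $S$ to remove the small divisors. Fibers are flat, so we assume that $C$ is not a fiber.

Let $w$ be a formal equation of $C$ with values in $N$, and choose coordinates at the nodes with $xy=w(1+O(w))$. Identify the thick part with a neighborhood of the zero section of $N|_{C^\circ}$ by a diffeomorphism which is holomorphic on the fibers. We arrange that the resulting coordinates $(x,f)$ satisfy $f=w(1+O(w))$ and equal $(x,xy)$ on the bidiscs. The $(0,1)$-vectors are then spanned by $\partial_{\bar f}$ and $\partial_{\bar x}+\mu\partial_x+\nu f\partial_f$, where $\mu,\nu$ are holomorphic in $f$ and vanish at $f=0$. Write $f=we^{B}$, with $B=\sum_{m\ge1}b_m(x)w^m$. Since $w$ is holomorphic,
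\begin{equation}\label{E:B}
\partial_{\bar x}B+\mu(x,we^B)\,\partial_xB=\nu(x,we^B).
\end{equation}
At a node write $\log(xy/w)=B^0(w)+B^+(x,w)+B^-(y,w)$, with $B^\pm(0,w)=0$. The series
\begin{equation}\label{E:Bt}
\widetilde B=B-\textstyle\sum\chi(x)\,B^-(we^B/x,w)
\end{equation}
extends over the disc $|x|<2$ as $B^0+B^+$. Its coefficients $\tilde b_m$ are continuous sections of $N^{-m}$ on $C$, holomorphic on these discs.

We next find a linear condition on $b_m$ when $N^m$ is close to the trivial local system. Represent $H^1(C,\R)$ by closed forms vanishing on the discs $|x|<3$, and let $H$ be a complement of the image of $H^1(S,\R)$. There is a unitary flat $L\in\Pic^0(S)$, close to $\OO_S$, such that $L|_C\otimes N^{-m}$ is the trivial bundle with connection $d+i\theta$, where $\theta\in H$ is small. By Lemma \ref{L:basic} and semicontinuity, $H^1(S,L^{-1}(-C))=0$. If $\theta=0$, then $w^{-m}$ lifts from $L^{-1}(mC)/L^{-1}(-C)$ to a global section of $L^{-1}(mC)$ without zeros on $C$, and $C$ is flat. So assume that $\theta\ne0$ for all such $m$.

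The space $H^1(C,\R)$ injects into $H^1(C,\OO_C)$, and $H^1(S,\R)\simeq H^1(S,\OO_S)$. By duality, the residues of the sections of $K_S(C)$ form the annihilator of $H^1(S,\OO_S)$. Also, the spaces $H^0(S,K_S(C)\otimes L)$ form a vector bundle for $L$ near $\OO_S$. Hence there are uniformly bounded sections $\Xi$ of $K_S(C)\otimes L$ whose residues $\alpha_0$ satisfy $|\int_C\theta\wedge\alpha_0|\ge c|\theta|$.

Write $\Xi=\frac{df}f\wedge\alpha(x,f)$ modulo $dx\wedge d\bar x$, and put $Q=\int_0^f(\alpha-\alpha_0)\frac{df}f$. Since $\Xi$ has type $(2,0)$, in the coordinates $(x,w)$ it equals $\frac{dw}w\wedge\sum\eta_mw^m$. Denoting the coefficient of $w^m$ by $[\,\cdot\,]_m$, we have
\[
\eta_m=m\bigl(b_m\alpha_0+[Q(x,we^B)]_m\bigr)\qquad(m\ge1).
\]
As $\Xi$ is closed, $(d+i\theta)\eta_m=0$ on $C^\circ$. The periods of $\eta_m$ on the two circles around a node are opposite, since up to sign both compute the double residue of $w^{-m}\Xi$. Stokes' theorem gives $\int\theta\wedge\eta_m=0$. Therefore the functional $\Lambda_m(b)=|\theta|^{-1}\int\theta\wedge b\,\alpha_0$ satisfies
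\begin{equation}\label{E:norm}
|\Lambda_m(\tilde b_m)|\le K\sup\bigl|[Q(x,we^B)]_m\bigr| .
\end{equation}
Here $Q$ depends on $m$, but it is majorized by the fixed series $\sum_{j\ge1}K^jf^j$. For the other values of $m$, put $\Lambda_m=0$.

A non-trivial unitary flat bundle on $C$ has no holomorphic sections, and $|\Lambda_m(1)|\ge c$ near the trivial one. Schauder estimates and the compactness of the group of unitary characters give, uniformly in $m$,
\begin{equation}\label{E:Schauder}
\|\tilde b_m\|_{C^{1,1/2}}\le K\bigl(\|\db\tilde b_m\|_{C^{0,1/2}}+|\Lambda_m(\tilde b_m)|\bigr).
\end{equation}
Put $\|B\|_n=\sum_{m\le n}\|b_m\|_{C^{1,1/2}}r^m$, and suppose that $\|B\|_{n-1}$ and $\|\widetilde B\|_{n-1}$ are at most $1$. Each of $\mu$, $\nu$, $Q$ and $B^-(f/x,w)$ is divisible by $f=we^B$. So \eqref{E:B}--\eqref{E:Schauder} yield $\|B\|_n+\|\widetilde B\|_n\le Kr$ for small $r$, with $K$ independent of $n$ and $r$. If $Kr\le1$, induction shows that $B$ and $\widetilde B$ converge. Hence $w$ converges, and Proposition \ref{P:Ueda} is proved. \qed

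\subsection{Consequences}\label{SS:conseq}

\begin{cor}\label{C:weights}
Let $C$ be semistable. On a punctured neighborhood of $C$ there are a smooth plurisubharmonic function $\psi$ and smooth functions $\psi_1\le\psi_2\le\dots\le\psi$ such that $\min(\psi_n,n)=\min(\psi,n)$ and
\[
dd^c\psi_n\ge-\omega'/n,\qquad t-K\le\psi_n\le K_nt,\qquad |d\psi_n|_{\omega'}\le Ke^{at},
\]
with $K$ and $a$ independent of $n$. If $C$ is flat, $\psi$ is pluriharmonic. Otherwise it is strictly plurisubharmonic.
\end{cor}

\begin{proof}
If $C$ is flat, take $\psi_n=\psi=-\log|s_C|$ for a flat metric. Otherwise take $\psi=g(\rho)$. Define $g_T$ to be equal to $g$ for $\rho\le T$ and to satisfy
\[
g_T''/g_T'=\rho^{-9/8}+\bigl(1-\chi_0(\rho-T)\bigr)\bigl(g''/g'-\rho^{-9/8}\bigr).
\]
Then $g_T'$ is bounded, increases with $T$, and is at most $g'$. By \eqref{E:rho}, $dd^cg_T(\rho)\ge-\omega'/n$ for large $T$. Take $\psi_n=g_{T_n}(\rho)$, with $T_n$ increasing fast enough.
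\end{proof}

In the non-flat case, $S-C$ is strongly pseudoconvex. It is therefore a modification of a normal Stein surface at finitely many points \cite{Nar}. Its compact curves form a negative definite configuration, and meromorphic functions defined outside a compact subset extend by the Hartogs--Levi theorem \cite{MP}; compare \cite[Lemma 5]{UedaSing}.

\begin{cor}\label{C:nonflat}
Let $C\subset S$ be any curve of fiber type.
\begin{enumerate}
\item If $C$ is not flat, then every curve disjoint from $C$ is negative definite, and every meromorphic function near $C$ is rational.
\item Flatness is preserved by formal isomorphisms of projective pairs.
\item If $C$ is flat and $\OO_C(D)$ is torsion, then $C$ is a fiber.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\pi:\widetilde S\to S$ as in \S\ref{SS:reduction}. If all connected components of $\pi^{-1}(C)$ are flat, summing the pluriharmonic functions $\psi$ over the fibers of $\pi$ shows that $C$ is flat. Otherwise the preceding remarks apply to one component, which is then the only one. Pulling back curves and taking traces of functions, we obtain (1).

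If $\OO(D)$ is unitary flat on $\mathscr C$, all components of $\pi^{-1}(C)$ have infinite type and are thus flat. This gives (2). In (3), a power of the local system is trivial by the maximum principle. So a power of $s_D$ is a function near $C$, and Lemma \ref{L:basic} applies.
\end{proof}

\section{Convergence of formal maps}\label{S:maps}

We now prove the convergence criterion behind Theorem \ref{B}. Let $C$ be of fiber type with simple normal crossings, put $t=-\log|s_D|$, and let $E$ be a vector bundle on $S$. A metric $h$ on $E$ over a punctured neighborhood of $C$ is {\bf moderate} if, in local frames and coordinates, $h$, $h^{-1}$ and $dh$ are $O(e^{at})$ for some $a$.

\begin{dfn}
The bundle $E$ is {\bf negative along $C$} if it has a moderate metric for which the curvature of $E^*$ satisfies, in the sense of Nakano,
\[
\Theta(E^*)\ \ge\ (\theta-Kt^{-2}\ell)\otimes\mathrm{Id},
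\]
where $\theta\ge0$ is a smooth form near $C$ with $\int_C\theta>0$.
\end{dfn}

\begin{thm}\label{T:maps}
Let $\phi:\mathscr C\to Z$ be a formal map to a complex manifold. If $\phi^*T_Z\simeq E|_{\mathscr C}$ with $E$ negative along $C$, then $\phi$ converges.
\end{thm}

The hypothesis is preserved by the pull-back $\pi$ of \S\ref{SS:reduction}, and convergence descends by taking traces. We therefore assume that $C$ is semistable.

\subsection{A positive metric}

\begin{lemma}\label{L:metric}
There is a complete K\"ahler open set $\Omega\subset S-C$, containing a punctured neighborhood of $C$, with the following properties. The functions $\psi,\psi_n$ can be taken to be defined on $\Omega$. After a modification of $E$ away from $C$, there is a metric on $E|_\Omega$, moderate along $C$, with $\Theta(E^*)\ge c\,\omega'\otimes\mathrm{Id}$.
\end{lemma}

\begin{proof}
Choose $c>0$ and real numbers $a_v$ so that $\theta+\sum a_vdd^cX_v-2c\omega$ has integral zero on every $C_v$. Let $p$ be given by Lemma \ref{L:graph}(1) for this form. Multiply $h$ by $\exp(\sum a_vX_v-p-2c\varepsilon_0\sum\sqrt{X_v})$. The curvature of $E^*$ is then at least $2c\omega'-Kt^{-2}\ell\ge c\omega'$ near $C$. If $C$ is flat, take $\Omega=\{\psi>c_0\}$, with the complete metric $\omega'-dd^c\log(\psi-c_0)$.

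Otherwise take $\Omega=S-C$. Extend $\psi$ and $\psi_n$ by taking a regularized maximum with a constant, and extend $h$ arbitrarily. Twisting $E$ by a divisor supported on the compact curves of $\Omega$, we make $\Theta(E^*)$ positive near these curves \cite{Grauert}. Let $p_1$ have compact support in $\Omega$ and coincide, on a large compact set, with a strictly plurisubharmonic function pulled back from the Stein reduction. For large $M$, the metric $he^{Mp_1}$ has the required positivity except on a compact set where $\psi$ is strictly plurisubharmonic. Multiply it by $e^{M'\psi_n}$, with $n\gg M'\gg M$.
\end{proof}

Rescaling $\omega'$ and renumbering the $\psi_n$, we may assume that $c=4$. From now on, norms are taken with respect to $h$ and $\omega'$.

\subsection{The equation}
By Borel's lemma there is a smooth map $\Phi$ near $C$ with Taylor expansion $\phi$ along $C$. Likewise there is a smooth isomorphism $E\simeq\Phi^*T_Z$ extending the formal one. Choose a smooth exponential map on $Z$ which is holomorphic on each tangent space near $0$; one obtains it by patching the local inverses $z'\mapsto z'-z$. Write $e(z,u)=\exp_{\Phi(z)}u$ and $F=-(\partial_ue)^{-1}\db_ze$. For a small section $u$ of $E$, the map $\exp_\Phi u$ is holomorphic if and only if
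\[
\db u=F(z,u).
\]
The form $F$ is holomorphic in $u$. Both $F(z,0)$ and $\partial_uF(z,0)$ vanish to infinite order along $C$. Through each point $(z,u)$ there passes a local solution, so $\db_zF+\sum F^j\wedge\partial_{u_j}F=0$. Thus, for every small section $u$,
\begin{equation}\label{E:integrable}
\db\bigl(F(\cdot,u)\bigr)=\textstyle\sum_j\bigl(\db u-F(\cdot,u)\bigr)^j\wedge\partial_{u_j}F(\cdot,u).
\end{equation}
Since $h$ is moderate, after multiplying it by $e^{M\psi_M}$ with $M$ large we have, near $C$,
\begin{equation}\label{E:quadratic}
|\partial_uF(z,u)-\partial_uF(z,0)|\le K|u|\qquad\text{for }|u|\le1 .
\end{equation}
The curvature of $E^*$ is still at least $3\omega'$.

\subsection{Linear estimates}
Define $G_n:\R\to[0,\infty)$ by $G_n(0)=0$ and
\[
G_n'=\chi_0\cdot\frac{n(1+G_n)^2}{n+(1+G_n)^2}.
\]
These functions are convex and increase with $n$. We have $G_n'\le\min(n,(1+G_n)^2)$, and $G_n'$ tends to $n$ at infinity. Moreover $G_n(2)\to\infty$, because the solutions of $G'=(1+G)^2$ with $G(1)\ge0$ blow up by time $2$. Put
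\[
\varphi_*=M\psi_M,\qquad \varphi_{n,\lambda}=\varphi_*+G_n(\psi_n-\lambda)\quad(\lambda\in\R),
\]
where $M$ is a new large constant. Let $\varphi$ be one of these weights, and set $\|u\|_\varphi^2=\int_\Omega|u|^2e^\varphi$. Let $W_\varphi$ be the closure of the compactly supported sections in the graph norm of $\db$. The dual of $(E,he^\varphi)$ has curvature at least $\omega'$, so the Bochner formula gives
\begin{equation}\label{E:Bochner}
\|u\|_\varphi\le\|\db u\|_\varphi\qquad(u\in W_\varphi).
\end{equation}

\begin{lemma}\label{L:linear}
There are constants $K,T_0$, independent of $\varphi$, with the following property. Let $\alpha$ be a smooth $E$-valued $(0,1)$-form supported in $\{t\ge T_0\}$, with $\|\alpha\|_\varphi<\infty$. Then there is a smooth $u\in W_\varphi$ such that $\gamma=\db u-\alpha$ satisfies
\[
\|u\|_{\varphi_*}+\|\gamma\|_\varphi+\sup_{t\ge T_0}(|u|+|\gamma|)\le K\Bigl(\|\alpha\|_{\varphi_*}+\|\db\alpha\|_\varphi+\sup(|\alpha|+|\db\alpha|)\Bigr).
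\]
\end{lemma}

\begin{proof}
Choose $u$ so that $\db u$ is the orthogonal projection of $\alpha$ onto $\db W_\varphi$, which is closed by \eqref{E:Bochner}. The $E^*$-valued $(2,1)$-form $\gamma^\#$ dual to $\gamma$ is then $\db$-closed. By H\"ormander's estimate for Nakano positive bundles on complete K\"ahler manifolds \cite[Th\'eor\`eme 4.1]{Dem}, we can write $\gamma^\#=\db\sigma$, where the dual norm of $\sigma$ is at most $\|\gamma\|_\varphi$. Since $\omega'$ is complete along $C$, we may integrate by parts:
\[
\|\gamma\|_\varphi^2=\Bigl|\int\alpha\wedge\db\sigma\Bigr|=\Bigl|\int\db\alpha\wedge\sigma\Bigr|\le\|\db\alpha\|_\varphi\|\gamma\|_\varphi .
\]
This bounds $\|\gamma\|_\varphi$. Then \eqref{E:Bochner} for the weight $\varphi_*$ bounds $\|u\|_{\varphi_*}$.

For large $M$ we have $|d\varphi|\le K(1+G_n)^2e^{at}\le Ke^{\varphi/4}$. So $\varphi$ has bounded oscillation on the ball $B_z$ of radius $\delta=c\,e^{-\varphi(z)/4}$ around a point $z$ near $C$. After rescaling this ball and making constant changes of frames, the moderate metrics $\omega'$ and $he^\varphi$, and their inverses, are uniformly bounded in $C^1$. The interior $W^{1,p}$ estimate, with $p>4$, for the elliptic system $\db\gamma=-\db\alpha$, $\db^*_\varphi\gamma=0$ gives
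\[
|\gamma(z)|\le K\bigl(\delta^{-2}\|\gamma\|_{L^2(B_z)}+\sup|\db\alpha|\bigr)\le K'\bigl(\|\gamma\|_\varphi+\sup|\db\alpha|\bigr).
\]
The same argument for $\db u=\alpha+\gamma$, with the weight $\varphi_*$, bounds $|u(z)|$.
\end{proof}

\subsection{Proof of Theorem \ref{T:maps}}
Let $T$ be large. Put $\varepsilon=e^{-T}$ and $\chi_T=\chi_0(t-T)$, so that $|d\chi_T|\le KT$. Constants $K$ below do not depend on $T,n,\lambda$. Write $|\cdot|_\infty$ for the supremum over $\{t\ge T\}$. Fix $\lambda_0\ge\sup\{\psi:t\le T+1\}$, so that $\varphi_{n,\lambda}=\varphi_*$ on $\{t\le T+1\}$ whenever $\lambda\ge\lambda_0$. Set
\[
\alpha(u)=\chi_TF(\cdot,u),\qquad\beta(u)=\db u-\alpha(u).
\]
Fix $n$. The space $W=W_{\varphi_{n,\lambda}}$ does not depend on $\lambda$. Call a smooth $u\in W$ \emph{$\lambda$-good} if
\[
\|u\|_{\varphi_*}+|u|_\infty+\|\beta(u)\|_{\varphi_{n,\lambda}}+|\beta(u)|_\infty\le\varepsilon .
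\]
The weights are $O(t)$ and $F(\cdot,0)$ vanishes to infinite order. So $\alpha(0)$ has finite norm for all our weights. For large $T$, the supremum and the $\varphi_*$-norm of $F(\cdot,0)$ on $\{t\ge T\}$ are at most $\varepsilon^2$. By dominated convergence, $u=0$ is $\lambda$-good for large $\lambda$.

Suppose that $u$ is $\lambda$-good and that $\lambda'=\lambda-1/n\ge\lambda_0$. Note that $\varphi_{n,\lambda'}\le\varphi_{n,\lambda}+1$. By \eqref{E:integrable},
\[
\db\alpha(u)=\db\chi_T\wedge F+\chi_T\textstyle\sum_j\bigl(\beta(u)+(\chi_T-1)F\bigr)^j\wedge\partial_{u_j}F .
\]
By \eqref{E:quadratic}, we have $|\partial_uF|\le K\varepsilon$ and $|F|\le|F(\cdot,0)|+K\varepsilon|u|$ on $\{t\ge T\}$. The terms not involving $\beta(u)$ are supported where the weight equals $\varphi_*$. Hence
\[
\|\alpha(u)\|_{\varphi_*}+|\alpha(u)|_\infty+\|\db\alpha(u)\|_{\varphi_{n,\lambda'}}+|\db\alpha(u)|_\infty\le KT\varepsilon^2 .
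\]
Let $u'$ and $\gamma$ be given by Lemma \ref{L:linear} for $\alpha(u)$ and $\varphi_{n,\lambda'}$. Then
\[
\db(u'-u)=\gamma-\beta(u),\qquad \beta(u')=\gamma+\alpha(u)-\alpha(u').
\]
The first identity and \eqref{E:Bochner} give $\|u'-u\|_{\varphi_{n,\lambda'}}\le K\varepsilon$. The second gives $|\beta(u')|\le|\gamma|+K\varepsilon|u'-u|$. So the four norms attached to $u'$ and $\lambda'$ add up to at most $KT\varepsilon^2$. Fix $T$ so that $KT\varepsilon\le1/2$. Then $u'$ is $\lambda'$-good. After finitely many steps we reach a $\lambda_0$-good section $u_n$.

Now let $n\to\infty$. On the punctured neighborhood $U=\{\psi>\lambda_0+2\}$, the weight is at least $\varphi_*+G_n(2)$ for large $n$, so $\beta(u_n)\to0$ in $L^2(U)$. Both $u_n$ and $\db u_n$ are uniformly bounded there. A subsequence therefore converges locally uniformly to a bounded solution $u$ of $\db u=F(\cdot,u)$. The holomorphic map $\exp_\Phi u$ extends across $C$.

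It remains to identify its Taylor expansion. For $m\le n$ and $\varphi=\varphi_{m,\lambda_0}\le\varphi_{n,\lambda_0}$, inequality \eqref{E:Bochner} gives
\[
\|u_n\|_\varphi\le\varepsilon+\|\alpha(0)\|_\varphi+K\varepsilon\|u_n\|_\varphi .
\]
Hence $\|u\|_{\varphi_{m,\lambda_0}}<\infty$ for all $m$. Since $\varphi_{m,\lambda_0}\ge mt/2$ near $C$, the smooth maps $\exp_\Phi u$ and $\Phi$ agree to infinite order along $C$. Thus $\phi$ converges. \qed

\section{Convergence of formal isomorphisms}

We now prove Theorems \ref{B} and \ref{A}. The first task is to find out when Theorem \ref{T:maps} applies to $T_S$.

\subsection{The stable model}
Let $C$ be of fiber type, with simple normal crossings and $K_S\cdot D>0$. Let $(V_1,C_1)$ be the resolved cyclic cover of a neighborhood $U$ of $C$, as in \S\ref{SS:reduction}, and let $G$ be its group. The curve $C_1$ is connected because $D$ is primitive. The cover is toric at every point, so $\Omega^1_S(\log C)$ pulls back to $\Omega^1_{V_1}(\log C_1)$. In particular $2p_a(C_1)-2=K_S\cdot D>0$.

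Contract successively the $(-1)$-curves of $C_1$, and then its $(-2)$-curves. We obtain a stable curve $C_0$ in a surface $V$ with a $G$-action, and $V-C_0\to U-C$ is an \'etale $G$-cover. At a node, $(V,C_0)$ is the quotient of $(\C^2,\{ab=0\})$ by a cyclic group of some order $e\ge1$, acting with weights $(1,-1)$. Elsewhere $V$ is smooth.

\begin{prop}\label{P:negative}
If $C_0$ is singular, or if there is no formal retraction of $V$ onto $C_0$, then $T_S$ is negative along $C$.
\end{prop}

\begin{proof}
Logarithmic forms on $V$ pull back to logarithmic forms on $V_1$. So it suffices to construct a $G$-invariant metric with the required estimates on $V-C_0$.

Suppose first that $C_0$ is singular, and let $\Sigma$ be the normalization of a component. In local coordinates $(a,b)$ with $\Sigma=\{b=0\}$, consider
\[
e^{g_1(a)}|da|^2+e^{g_2(a)/4}\,|b|^{-3/2}|db|^2 ,
\]
where $e^{g_1}$ and $e^{g_2}$ are metrics on the tangent and normal bundles of $\Sigma$ minus the nodes. In the uniformizing coordinates at a node, we require $e^{g_1}|a|^{3/2}$ and $g_2$ to be constant. Summing over the branches of $\Sigma$ at nodes, we find
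\[
\frac1{2\pi}\int dd^cg_1=2g(\Sigma)-2+\sum\Bigl(1-\frac1{4e}\Bigr),\qquad \frac1{2\pi}\int dd^cg_2=\sum\frac1e .
\]
Both numbers are positive, the first by stability. So we can choose both forms semi-positive, and positive on a common disc. Linearizing the stabilizers of the nodes and averaging, we make all choices $G$-invariant.

Patch these metrics on the thick part by an invariant partition of unity. In the multivalued holomorphic frame $(\partial_a,b^{3/4}\partial_b)$, the result is $\mathrm{diag}(e^{g_1},e^{g_2/4})+O(|b|^{1/4})$. The logarithmic derivatives of the error satisfy the same bound. So the dual curvature is $\mathrm{diag}(dd^cg_1,\frac14dd^cg_2)+O(|b|^{1/4}\ell)$. On a neck, the two metrics to be joined have the form $c_1|a|^{-3/2}|da|^2+c_2|b|^{-3/2}|db|^2$ and are flat. Interpolate the constants by a cut-off function of $\log|a|/\log|ab|$. This creates curvature $O(t^{-2}\ell)$, as allowed.

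Suppose now that $C_0$ is smooth, with normal bundle $N_0$. A retraction of $jC_0$ onto $C_0$ is unique if it exists, because $H^0(T_{C_0}\otimes N_0^{-i})=0$ for all $i$. So there is a largest $j\ge1$ for which it exists. Choose coordinates $(x,f)$ in which it is given by $x$ and $C_0=\{f=0\}$. The terms of order $f^j$ in the transition functions of $x$ define a non-zero class $\mu\in H^1(T_{C_0}\otimes N_0^{-j})$. The vector fields $f^j\partial_x$ and $f\partial_f$ generate a $G$-invariant locally free sheaf $\mathcal T$, equal to $T_V$ off $C_0$. There is an exact sequence
\[
0\to\OO_{C_0}\to\mathcal T^*|_{C_0}\to K_{C_0}\otimes N_0^{j}\to0
\]
with class $\pm j\mu\ne0$. A quotient line bundle of degree at most zero would split it. Hence all quotients have positive degree, and $\mathcal T^*|_{C_0}$ is ample \cite{Har71}. It therefore has a metric of positive curvature \cite{CF}. Average the dual metric over $G$, which preserves its negativity, and extend it to a smooth invariant metric on $\mathcal T$. In the frame $(\partial_x,f\partial_f)$, the $dx\wedge d\bar x$ block of $\Theta(\mathcal T^*)$ is positive definite and the other blocks are $O(|f|)$.
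\end{proof}

\subsection{Formal retractions}
The next proof adapts the usual argument for Bogomolov's restriction theorem.

\begin{lemma}\label{L:Bog}
Let $E$ be a rank two bundle on $S$, and let $\mathscr L\subset E|_{\mathscr C}$ be a saturated invertible subsheaf with $2\mathscr L\cdot D>c_1(E)\cdot D$. Then $\mathscr L$ is the completion of a subsheaf of $E$.
\end{lemma}

\begin{proof}
After blowing up points of $C$, we may assume that $\mathscr Q=E|_{\mathscr C}/\mathscr L$ is invertible. The bundle $E_n=\ker(E\to\mathscr Q|_{nD})$ satisfies
\[
(c_1^2-4c_2)(E_n)=(c_1^2-4c_2)(E)+2n\bigl(2\mathscr L-c_1(E)\bigr)\cdot D>0
\]
for large $n$. By Bogomolov's theorem \cite{Bog}, there is an invertible subsheaf $A\subset E_n$ such that $2A-c_1(E_n)$ has positive square and positive degree. By the Hodge index theorem, this class is positive on $D$. So $A\cdot D>\frac12c_1(E)\cdot D>\mathscr Q\cdot D$, and the map $A\to\mathscr Q$ vanishes. The saturation of $A$ is the required subsheaf.
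\end{proof}

\begin{cor}\label{C:retraction}
If $C_0$ is smooth, a formal retraction $r$ of $V$ onto $C_0$ is unique and converges.
\end{cor}

\begin{proof}
We saw the uniqueness above. So $r$ is equivariant and descends to a formal map $\mathscr C\to C_0/G$. Let $\mathscr L\subset T_S|_{\mathscr C}$ be the kernel of its differential. On $V_1$, the pull-backs of $\mathscr L$ and $\ker dr$ differ by a divisor supported on $C_1$. Since $\ker dr|_{C_0}=N_0$, we get $\mathscr L\cdot D=0$, whereas $c_1(T_S)\cdot D<0$. By Lemma \ref{L:Bog}, $\ker dr$ is a convergent foliation. It is transverse to $C_0$, and $r$ is the projection along its leaves.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $\phi:\mathscr C\to\mathscr C'$ be a formal isomorphism. The surface $S'$ is smooth along $C'$, so we may assume that it is smooth. We may also assume that $C$ has simple normal crossings. It suffices to prove convergence: if $C$ is not flat, Corollary \ref{C:nonflat} then shows that $\phi$ and $\phi^{-1}$ are rational.

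Since $\phi^*T_{S'}\simeq T_S|_{\mathscr C}$, Theorem \ref{T:maps} and Proposition \ref{P:negative} leave only the case where $C_0$ is smooth and has a formal retraction. Both the formal and the convergent $m$-th roots of $\OO(D)$ form a torsor under $H^1(C,\mathbb Z/m)$. So we can choose the covers compatibly, and $\phi$ lifts to an equivariant formal isomorphism $\phi_0$ from $(V,C_0)$ to $(V',C_0')$. By Corollary \ref{C:retraction}, it commutes with holomorphic retractions $r$ and $r'$. We must show that $\phi_0$ converges. By Lemma \ref{L:basic} and a norm argument, formal functions on $V$ are constant.

If $C$ is flat, then so is $C'$, and $C_0,C_0'$ have holomorphic equations $w,w'$ with values in the flat bundle $N_0$. The quotient $\phi_0^*w'/w$ is a formal function, hence constant. So $\phi_0$ is linear in the coordinates $(r,w)$ and $(r',w')$.

Suppose that $C$ is not flat. Divide $V$ and $V'$ by the subgroup of $G$ which acts trivially on $C_0$; the quotients are smooth. Now $G$ acts faithfully on $C_0$, and $V$ is bimeromorphic to $U\times_{C_0/G}C_0$. By Corollary \ref{C:nonflat}, the map $U\to C_0/G$ is rational. Hence $V$ is an open subset of a smooth projective model of $S\times_{C_0/G}C_0$, on which $r$ extends to a fibration with section $C_0$. By Lemma \ref{L:section}, $V$ is a neighborhood of a section of a $\PP^1$-bundle over $C_0$. The same holds for $V'$.

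The Schwarzian derivative of $\phi_0$ along the fibers is a formal section of
\[
K_{V/C_0}^{2}=r^*N_0^{2}\otimes\OO(-4C_0).
\]
If it were non-zero, $\OO(jC_0)$ would be formally unitary flat for some $j\ge4$. Then $C_0$ would be flat by Proposition \ref{P:Ueda}, and so would $C$. Thus $\phi_0$ is a M\"obius transformation on each fiber. Its coefficients are determined by the $2$-jet of $\phi_0$ along $C_0$, so $\phi_0$ converges. \qed

\subsection{Proof of Theorem \ref{A}}
Let $\phi:\mathscr C\to\mathscr C'$ be a formal isomorphism, with $S'$ smooth. The first three cases are classical.

If $C$ is negative definite, contract $C$ and $C'$ \cite{Grauert}. Approximate the induced formal isomorphism of singularities by a convergent one \cite{Artin}. An approximation of high order matches the primary ideals whose blow-ups are the two neighborhoods, so it lifts.

If $C$ is not negative semi-definite, it supports a divisor with ample normal bundle. The field of formal rational functions then has transcendence degree two \cite[Theorem 6.7]{Har68}. So $\phi$ is algebraic, and hence convergent.

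If $C$ is a fiber, then so is $C'$, by Lemma \ref{L:basic}. Then $\phi$ is a formal arc in the scheme of isomorphisms between fibers, over the product of the two bases. A convergent arc with the same $1$-jet \cite{Artin} gives the biholomorphism; compare \cite{Hir}.

Suppose from now on that $C$ is of fiber type and is not a fiber. By Riemann--Roch, $K_S\cdot D\ge0$. If $K_S\cdot D>0$, both assertions follow from Theorem \ref{B} and Corollary \ref{C:nonflat}(3).

It remains to treat the case where $K_S\cdot D=0$ and $\OO_D(D)$ has finite order $m$; compare \cite[Article 1, Theorem 6.12]{Neeman}. Contract the $(-1)$-curves in $C$ and $C'$, so that $K_S\cdot C_v=0$ for all $v$. Then either $C$ is smooth elliptic or all its components are rational. Also, $\OO_D(jD)$ has no cohomology for $0<j<m$ \cite[Section 2]{Mum}. If $H^1(S,\OO_S)=0$, it follows that $h^0(mD)\ge2$, and $C$ is a fiber. By Lemma \ref{L:basic}, $C$ is therefore elliptic and maps to the Albanese variety of $S$ by an isogeny.

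Pull back $S$ by this isogeny. The preimage of $C$ consists of as many disjoint copies of $C$ as the degree. Since $C$ is not flat, Corollary \ref{C:nonflat}(1) shows that the degree is one. By Lemma \ref{L:section}, we may assume that $S=\PP(\mathcal E)$ and that $C$ is a section. The corresponding extension does not split, because $C$ is not flat. So, up to a twist, $\mathcal E$ is the non-trivial extension of $\OO_C$ by $\OO_C$. The same description holds for $(S',C')$, which gives the birational map. \qed

\section{Beyond Theorem \ref{A}}

\subsection{Proof of Theorem \ref{Cthm}}
Let $(S,C)$ be the pair just described, which is Serre's example. The surface $S-C$ is Stein. Let $F$ be a fiber of the ruling and put $L=K_S(F)$. Then $L\cdot C=1$, so $H^1(\mathscr C,L)=0$. On the other hand, $H^1(S,L)=H^1(S,\OO(-F))^*\ne0$. Take a non-split extension $0\to L\to E\to\OO_S\to0$, and put
\[
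M=\PP(E\oplus\OO_S^{n-3}),\qquad M'=\PP(L\oplus\OO_S^{n-2}).
\]
The preimages of $C$ are smooth hypersurfaces with trivial normal bundles and isomorphic formal completions.

Suppose that their germs are biholomorphic. There are no rational curves near $C$, so the biholomorphism preserves the projections to $S$. Hence $E\oplus\OO^{n-3}\simeq L_1\oplus L_0^{\oplus(n-2)}$ near $C$, with $L_i\cdot C=i$. Every map $L\to L_0$ vanishes, so $L=L_1$ and the extension splits near $C$. By Hartogs' theorem on $S-C$, the splitting extends to $S$. This is a contradiction. \qed

\subsection{Curves of Halphen type}
We do not determine which curves of Halphen type satisfy the projective formal principle. Besides the examples of \cite{FT}, there are counterexamples which involve no small divisors.

Blow up nine smooth points of a nodal plane cubic, as in \cite{UedaSing}, so that the strict transform $C$ has a fixed non-unitary normal bundle $N$. These pairs form an eight-dimensional family. For any two of them, there are local isomorphisms inducing a common isomorphism of $(C,N)$. The obstructions to gluing these formally lie in $H^1(C,T_S(-\log C)\otimes N^{-j})$, $j\ge1$. These groups vanish, since $T_S(-\log C)|_C$ is an extension of trivial line bundles. So all the pairs are formally isomorphic.

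By Corollary \ref{C:nonflat}, a biholomorphism of germs is birational. For very general members of the family it is biregular, because no curve is disjoint from $C$. Each surface arises from only countably many configurations. Hence there are uncountably many distinct germs.

\subsection{Flat curves}
The last assertion of Theorem \ref{B} fails for flat curves. Let $C$ have genus at least three and a fixed-point-free involution, and let $N$ be a non-torsion point of the Prym variety. The involution lifts to $\PP(\OO_C\oplus N)$, exchanging the two disjoint sections. The quotient map is an isomorphism near each section, but the two surfaces have different irregularities. The following remains open.

\begin{question}
In Theorem \ref{B}, suppose that $C$ is flat. Is the graph of every formal isomorphism $\mathscr C\to\mathscr C'$ contained in an algebraic surface of $S\times S'$?
\end{question}

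\begin{thebibliography}{99}

\bibitem{AN} O. Amini and N. Nicolussi, \emph{Moduli of hybrid curves II: Tropical and hybrid Laplacians}, preprint, 2022.

\bibitem{Arnold} V. I. Arnold, \emph{Bifurcations of invariant manifolds of differential equations, and normal forms of neighborhoods of elliptic curves}, Funkcional. Anal. i Prilo\v zen. 10 (1976).

\bibitem{Artin} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Bog} F. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. 13 (1979).

\bibitem{CF} F. Campana and H. Flenner, \emph{A characterization of ample vector bundles on a curve}, Math. Ann. 287 (1990).

\bibitem{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti and J. Zhang, \emph{Compact K\"ahler surfaces with semipositive anticanonical bundle}, arXiv:2609.26716.

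\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{FT} S. Filip and V. Tosatti, \emph{Nonlinearizable embeddings of elliptic curves in rational surfaces}, arXiv:2605.04160.

\bibitem{Grauert} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem{Har68} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).

\bibitem{Har71} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971).

\bibitem{Hir} A. Hirschowitz, \emph{On the convergence of formal equivalence between embeddings}, Ann. of Math. 113 (1981).

\bibitem{Koike} T. Koike, \emph{Ueda theory for compact curves with nodes}, Indiana Univ. Math. J. 66 (2017).

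\bibitem{Koike26} T. Koike, \emph{Ueda-type linearization for singular curves}, arXiv:2612.09133.

\bibitem{KT} T. Koike and M. Takakura, \emph{Ueda-type linearization of global complete intersections in compact K\"ahler manifolds}, arXiv:2612.34962.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{MP} J. Merker and E. Porten, \emph{The Hartogs extension theorem on $(n-1)$-complete complex spaces}, J. Reine Angew. Math. 637 (2009).

\bibitem{Mum} D. Mumford, \emph{Enriques' classification of surfaces in char $p$. I}, in Global Analysis, Univ. Tokyo Press, 1969.

\bibitem{Nar} R. Narasimhan, \emph{The Levi problem for complex spaces. II}, Math. Ann. 146 (1962).

\bibitem{Neeman} A. Neeman, \emph{Ueda theory: theorems and problems}, Mem. Amer. Math. Soc. 81 (1989), no. 415.

\bibitem{PT} J. V. Pereira and O. Thom, \emph{On the formal principle for curves on projective surfaces}, Math. Ann. 381 (2021); arXiv:1906.12219.

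\bibitem{Totaro} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem{Ueda} T. Ueda, \emph{On the neighborhood of a compact complex curve with topologically trivial normal bundle}, J. Math. Kyoto Univ. 22 (1982/83).

\bibitem{UedaSing} T. Ueda, \emph{Neighborhood of a rational curve with a node}, Publ. Res. Inst. Math. Sci. 27 (1991).

\end{thebibliography}

\end{document}
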